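\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{remark}[equation]{Remark}
\newtheorem{step}{Step}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\area}{area}

\title{Smoothing double points of minimal surfaces in $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

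\begin{document}
\maketitle

\begin{abstract}
  \noindent
  Two crossing planes in $\R^3$ can always be desingularized by minimal surfaces, and so can two planes meeting at a point in $\R^5$.
  We prove that in $\R^4$ this is almost never possible:
  the angles for which two transverse planes form the asymptotic cone of a connected minimal surface make up a locally finite union of analytic arcs and points.
  Nothing is assumed about genus, orientability, or total curvature.
  As a consequence, Allard's regularity theorem extends across a generic double point.
  Moreover, for a generic metric on a closed $4$--manifold, every self-transverse closed minimal surface is isolated among minimal surfaces of all topological types.
  The proof adapts the obstruction to ghost components found by Doan and Walpuski.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Can a point at which two sheets of a minimal surface cross be smoothed out by nearby minimal surfaces?}
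After rescaling, this asks whether two planes are the asymptotic cone of a connected minimal surface.
In $\R^3$ the answer is yes, by Scherk's singly periodic surfaces.
For two planes meeting at a point in $\R^5$ it is also yes, by the catenoids of Hoffman and Osserman \cite{HO}, which grow logarithmically in the fifth direction.
Dimension four is the one in which isolated double points are stable under perturbation, and there neither construction is available.
This article shows that in dimension four the answer is no for almost every pair of planes.

A \textbf{minimal surface} is a proper, weakly conformal harmonic map, non-constant on each component, from a surface without boundary.
It may be branched, disconnected, non-orientable, or of infinite topological type.
Topological notions refer to the domain.

\subsection{Necks}

Denote by $\cP$ the manifold of pairs $(P_1,P_2)$ of $2$--planes in $\R^4$ with $P_1\cap P_2=\{0\}$.
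Up to isometry, such a pair is determined by its principal angles, which range over the triangle
\[
  \Delta := \{(\alpha,\beta) : 0<\alpha\le\beta\le\pi/2\}.
\]

\begin{definition}
  A \textbf{neck} for $(P_1,P_2)\in\cP$ is a connected minimal surface $S$ in $\R^4$ such that $S/R_k\to P_1+P_2$ as varifolds for some sequence $R_k\to\infty$.
  The pair is \textbf{exceptional} if it has a neck.
  Denote by $\cW\subset\cP$ the set of exceptional pairs and by $W\subset\Delta$ the set of their angles.
\end{definition}

If $\alpha=\beta$, then both planes are complex lines for some orthogonal complex structure.
In that case a smooth conic, known as the Lagrangian catenoid, is a neck.

\begin{theorem}
  \label{Thm_Necks}
  ~
  \begin{enumerate}
  \item
    The set $W$ is closed in $\Delta$ and is a locally finite union of real analytic arcs and points.
    In particular, $\cW$ is closed and has measure zero.
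  \item
    If $(P_1,P_2)\notin\cW$, then every minimal surface in $\R^4$ which has $P_1+P_2$ as a tangent cone at infinity is a union of two planes.
  \item
    For every $\alpha_0>0$, the necks with $\alpha\ge\alpha_0$ have only finitely many topological types.
  \end{enumerate}
\end{theorem}

The dimension of $W$ cannot be lowered, even away from the diagonal.
Appendix~\ref{Sec_Example} checks that $W$ contains the arc $2\sin(\alpha/2)=\sin\beta$.

\begin{remark}
  Theorem~\ref{Thm_Necks} is an analogue in codimension two of Schoen's theorem on minimal surfaces with two ends \cite{Sch}.
  Schoen's method of moving planes does not work in this codimension.
  Calibrations are not available either: by Morgan \cite{Mor}, two planes with $\alpha\neq\beta$ are not area minimizing for any choice of orientations.

  The earlier results for $\alpha\neq\beta$ that we are aware of all fix the topological or conformal type.
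  Orientable necks of genus zero are conics \cite{HO}.
  Orientable necks of genus one were excluded by Lamm and Sch\"atzle \cite{LS} and by Lee \cite{Lee}, who also treated hyperelliptic surfaces of genus other than four.
  Lee and Yeon \cite{LY1,LY2} study a related problem with three ends.
\end{remark}

\begin{remark}
  We do not determine $W$.
  In particular, Lee's question \cite{Lee} of whether an orientable neck of positive genus exists is answered here, in the negative and for all genera at once, only for angles outside $W$.
  On the exceptional arcs it remains open.
\end{remark}

The Willmore energy $\frac14\int|H|^2$ of a closed immersed surface is $4\pi m$ plus the Willmore energy of its inversion at a point of multiplicity $m$ \cite{LiYau}.
If $m=2$ and the sheets are transverse, then the inverted surface has the two tangent planes as its cone at infinity.
This gives the following.

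\begin{cor}
  If a closed, connected, immersed surface in $\R^4$ has a transverse double point whose tangent planes are not exceptional, then its Willmore energy is strictly greater than $8\pi$.
\end{cor}

\subsection{Limits of minimal surfaces}

Allard's theorem \cite{All} upgrades varifold convergence to smooth convergence wherever the limit has density one.
The next result does the same at almost every transverse double point.

\begin{theorem}
  \label{Thm_Limits}
  Let $M$ be a Riemannian $4$--manifold.
  Let $(\Sigma_k)$ be a sequence of minimal surfaces in $M$ which converges as varifolds to an immersed minimal surface $\Sigma$, and let $x$ be a transverse double point of $\Sigma$.
  After passing to a subsequence, one of the following holds:
  \begin{enumerate}
  \item
    Near $x$, $\Sigma_k$ consists of two discs which converge smoothly to the two sheets of $\Sigma$.
  \item
    The tangent planes of $\Sigma$ at $x$ are exceptional, and near $x$, $\Sigma_k$ is diffeomorphic to a fixed neck for them.
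  \end{enumerate}
\end{theorem}

\begin{remark}
  No bound on the genus or the total curvature of $\Sigma_k$ is assumed.
  Becker-Kahn \cite{BK} proved a regularity theorem near transverse pairs of planes for varifolds which are already known to be two-valued Lipschitz graphs.
  Fine \cite[Section 1.3]{Fin} met the present problem when counting minimal surfaces in hyperbolic $4$--space.
  He argued heuristically that a double point should generically fail to be smoothable, and suggested an obstruction analysis in twistor space.
  Theorems~\ref{Thm_Necks} and \ref{Thm_Limits} prove that it does fail, though they do not give the codimension predicted there.
\end{remark}

\begin{theorem}
  \label{Thm_Generic}
  Let $M$ be a closed $4$--manifold.
  There is a residual set of smooth Riemannian metrics on $M$ with the following property.
  Let $\Sigma$ be a closed, immersed minimal surface whose only self-intersections are transverse double points.
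  If closed minimal surfaces $\Sigma_k$, of arbitrary topological types, converge to $\Sigma$ as varifolds, then $\Sigma_k=\Sigma$ for $k\gg1$.
\end{theorem}

\begin{remark}
  For generic metrics, White \cite{W19} and Moore \cite{Moo} showed that the hypothesis on self-intersections holds for every immersed minimal surface which is not a multiple cover.
  Moore also showed that generically $\alpha\neq\beta$ at every double point.
\end{remark}

\subsection{Ghost components}

The method comes from the theory of pseudo-holomorphic curves.
When such curves degenerate, part of the domain may collapse to a point and form a \emph{ghost component}.
Doan and Walpuski \cite{DW}, following Ionel \cite{Ion} and Zinger \cite{Zin}, pair the equation with holomorphic differentials on the ghost; see also \cite{ES}.
The leading term of the resulting obstruction involves the value of a differential at a node.
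Since the differentials have no base point there, this imposes a non-trivial condition on the limit, whatever the genus of the ghost.
Generic data violate the condition.

A neck is a ghost seen at its own scale.
The leading term of its obstruction is the $1/r$ term in the expansion of an end.
For an orientable neck, one component of this term is the value at that end of a holomorphic differential, and it is non-zero if the genus is positive.
In general we prove non-vanishing by a version of Gronwall's area theorem which needs only a degree modulo two (Proposition~\ref{Prop_LeadingTerm}).
Sard's theorem then turns the non-vanishing into a constraint on the angles.

\section{Minimal surfaces of density two}

This section reduces Theorem~\ref{Thm_Limits} to the study of necks.
We embed $M$ isometrically in some $\R^N$ and work in the following setting.

\begin{situation}
  \label{Sit}
  Let $M\subset\R^N$ be a $4$--dimensional submanifold and $x\in M$.
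  Let $(\Sigma_k)$ be a sequence of minimal surfaces in a neighborhood of $x$ in $M$ which converges as varifolds to $D_1+D_2$.
  Here $D_1$ and $D_2$ are embedded discs which meet transversely at $x$ and nowhere else.
  Set $P_i:=T_xD_i$ and $K:=P_1+P_2$.
\end{situation}

\subsection{Blow-ups}

We use the following standard facts \cite{All,Sim}.
The surfaces $\Sigma_k$ have uniformly bounded mean curvature in $\R^N$.
Hence there is a constant $c$ such that
\[
  \Theta_k(y,r):=e^{cr}\,\frac{\area(\Sigma_k\cap\bar B_r(y))}{\pi r^2}
\]
is non-decreasing in $r$.
Its limit $\Theta_k(y,0)$ is the number of preimages of $y$, counted with multiplicity.
The function $\Theta_k$ is upper semi-continuous.
Since $D_1+D_2$ has density two at $x$,
\begin{equation}
  \label{Eq_Upper}
  \limsup_{k\to\infty}\Theta_k(y_k,s_k)\le2
  \quad\text{whenever } y_k\to x \text{ and } s_k\to0.
\end{equation}

A \textbf{blow-up} is a subsequential varifold limit of $(\Sigma_k-y_k)/s_k$ with $y_k\in M$, $y_k\to x$, and $s_k\to0$.
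Every such sequence has a convergent subsequence, and the limit is a stationary integral varifold in $T_xM\cong\R^4$.
A blow-up whose density ratios at the origin are constant is a cone.
By a diagonal argument, a tangent cone of a blow-up, at a point or at infinity, is again a blow-up.

By Allard's theorem, near a point of density one the limit is a smooth embedded surface, and the approximating surfaces are single graphs converging smoothly.

\begin{lemma}
  \label{Lem_Gap}
  A blow-up which is a cone of density less than two is a plane of multiplicity one.
\end{lemma}

\begin{proof}
  By Allard and Almgren \cite{AA76}, the link of the cone is a finite geodesic network in $S^3$.
  The density is less than two everywhere.
  Hence every edge has multiplicity one and every vertex has valence three.

  Suppose that there is a vertex.
  Consider a small ball in a hyperplane orthogonal to the corresponding ray, centered on the ray.
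  Near the boundary of this ball the convergence is smooth.
  A generic parallel ball therefore meets the approximating surfaces in compact $1$--manifolds with exactly three boundary points, which is impossible.
  Thus the link is a union of great circles.
  Since its length is less than $4\pi$, there is only one.
\end{proof}

\subsection{Behavior at intermediate scales}

The next lemma says that the two planes cannot rotate as the scale decreases.
Estimates of this kind go back to \cite{AA81}; for surfaces there is a short direct proof.

\begin{lemma}
  \label{Lem_NoDrift}
  Let $y_k\in M$ converge to $x$ and let $r_k\ge0$ converge to zero.
  Suppose that $\Theta_k(y_k,r_k)\to2$.
  If $s_k>0$, $s_k\to0$, and $r_k/s_k\to0$, then $(\Sigma_k-y_k)/s_k\to K$, smoothly away from the origin.
\end{lemma}

\begin{proof}
  Set $\Sigma_k^s:=(\Sigma_k-y_k)/s$.
  By monotonicity and \eqref{Eq_Upper}, every blow-up centered at $y_k$ at scales which tend to zero and are at least $s_k$ is a cone.

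  \setcounter{step}{0}
  \begin{step}
    \emph{Reduction to a long annulus.}
  \end{step}

  Fix a metric $d$ inducing varifold convergence.
  If $\delta>0$ is small, then every stationary integral cone within distance $\delta$ of $K$ is a sum of two transverse planes.
  Indeed, by Allard's theorem its link consists of two closed geodesics close to the link of $K$.
  Choose $\rho_k\to0$ so slowly that $\rho_k\ge s_k$ and $\Sigma_k^{\rho_k}\to K$.

  Suppose that the lemma fails.
  Since $\Sigma_k^s$ is continuous in $s$, for some small $\delta$ and along a subsequence there are $\sigma_k\in[s_k,\rho_k]$ with
  \[
    d(\Sigma_k^{\sigma_k},K)=\delta
    \quad\text{and}\quad
    d(\Sigma_k^s,K)\le\delta\ \text{ for } s\in[\sigma_k,\rho_k].
  \]
  Every blow-up at scales in $[\sigma_k,\rho_k]$ is then a pair of transverse planes, and the convergence is smooth away from the origin.
  Hence, for some $L_k\to\infty$, the part of $\Sigma_k$ on which $\sigma_k/L_k<|y-y_k|<L_k\rho_k$ consists of two annuli.
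  To reach a contradiction, it suffices to show that each annulus converges to the same plane at scale $\sigma_k$ as at scale $\rho_k$.

  \begin{step}
    \label{Step_Conformal}
    \emph{Conformal coordinates.}
  \end{step}

  Parametrize one of the annuli conformally by $y_k+f_k(t,\theta)$, with $t$ in an interval, $\theta\in\R/2\pi\mathbf Z$, and $t$ increasing outwards.
  Suppose that $\lambda_k:=|f_k(t_k,0)|\in[\sigma_k,\rho_k]$.
  After rescaling by $\lambda_k$, the annuli subconverge smoothly to a punctured plane.
  On them, $e^{t-t_k+i\theta}$ is an injective holomorphic function without zeros, with non-zero winding number, and equal to $1$ at a base point.
  Such functions subconverge to an injective holomorphic map $\C^*\to\C^*$.
  This map is linear, by the choice of the direction of $t$.
  Therefore
  \begin{equation}
    \label{Eq_Polar}
    \lambda_k^{-1}f_k(t_k+t,\theta)\to\re(ve^{t+i\theta})
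    \quad\text{in } C^\infty_{\mathrm{loc}}(\R\times S^1),
  \end{equation}
  where the real and imaginary parts of $v$ are an orthonormal basis of the limiting plane.

  \begin{step}
    \emph{An almost conserved quantity.}
  \end{step}

  Set
  \[
    v_k(t):=e^{-t}\int_0^{2\pi}(f_k+\partial_tf_k)\,e^{-i\theta}\,\rd\theta.
  \]
  Integration by parts in $\theta$ gives
  \[
    v_k'(t)=e^{-t}\int_0^{2\pi}(\partial_t^2f_k+\partial_\theta^2f_k)\,e^{-i\theta}\,\rd\theta.
  \]
  Consider the range of $t$ in which $\sigma_k\le|f_k(t,0)|\le\rho_k$.
  There, by \eqref{Eq_Polar}, the quantities $e^t|v_k|$, $|f_k|$, and $|\rd f_k|$ are uniformly comparable, and $\partial_t\log|f_k|\ge1/2$.
  The parametrization is a harmonic map into $M$, so its Euclidean Laplacian is bounded by $c|\rd f_k|^2$.
  Hence $|v_k'|\le c\,|f_k(t,0)|\,|v_k|$.
  The integral of $|f_k(t,0)|$ over this range is at most $2\rho_k$.
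  Thus the relative change of $v_k$ tends to zero.
  By \eqref{Eq_Polar}, the direction of $v_k$ determines the limiting plane, which is therefore the same at both ends.
\end{proof}

\subsection{The ends of a neck}

Denote by $v\cdot w$ the complex bilinear extension of the inner product to $\C^4$.
A non-zero vector $a\in\C^4$ with $a\cdot a=0$ determines the plane spanned by its real and imaginary parts.

\begin{prop}
  \label{Prop_Ends}
  A neck for $(P_1,P_2)$ is parametrized by a weakly conformal harmonic map $f\colon X\setminus\{p_1,p_2\}\to\R^4$, where $X$ is a closed, connected surface with a conformal structure.
  In a conformal coordinate $z$ centered at $p_i$,
  \begin{equation}
    \label{Eq_Expansion}
    f=2\re\Big(\frac{a_i}{z}+m_iz\Big)+\mathrm{const}+O(|z|^2),
  \end{equation}
  where $a_i$ determines $P_i$, and $a_i\cdot a_i=a_i\cdot m_i=0$.
\end{prop}

\begin{proof}
  Let $S$ be the neck and let $s_j\to\infty$.
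  Choose $R_j$ with $S/R_j\to P_1+P_2$ and $R_j/s_j\to\infty$.
  Lemma~\ref{Lem_NoDrift}, applied to $S/R_j$ with $y_j=0$ and $r_j=\sqrt{s_j}/R_j$, shows that $S/s_j\to P_1+P_2$.
  Hence outside a large ball $S$ consists of two annuli.
  By the argument of Step~\ref{Step_Conformal}, each is conformally a punctured disc on which $\log|f|/\log|z|\to-1$ as $z\to0$.
  This yields $X$.

  Since $f$ is harmonic, it has an expansion of the form \eqref{Eq_Expansion} with $a_i\neq0$ and an additional term $2\nu_i\log|z|$, where $\nu_i\in\R^4$.
  The equation $\partial_zf\cdot\partial_zf=0$ gives
  \[
    a_i\cdot a_i=0,\qquad a_i\cdot\nu_i=0,\qquad \nu_i\cdot\nu_i=2a_i\cdot m_i.
  \]
  By the divergence theorem, $\nu_1=-\nu_2$.
  This vector is thus orthogonal to both $P_1$ and $P_2$, and so it vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Limits}}

We prove a more precise statement.

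\begin{prop}
  \label{Prop_Alternative}
  In Situation~\ref{Sit}, after passing to a subsequence, one of the following holds:
  \begin{enumerate}
  \item
    Near $x$, $\Sigma_k$ consists of two discs which converge smoothly to $D_1$ and $D_2$.
  \item
    There are $y_k\to x$, $r_k\to0$, and a neck $S$ for $(P_1,P_2)$ such that $(\Sigma_k-y_k)/r_k\to S$ smoothly on compact sets.
    Moreover, for every $\varepsilon>0$ there are $R,\rho>0$ such that, for $k\gg1$, the part of $\Sigma_k$ on which $Rr_k<|y-y_k|<\rho$ consists of two annular graphs of slope at most $\varepsilon$ over $P_1$ and $P_2$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Let $r_k\ge0$ be the least radius such that $\Theta_k(y_k,r_k)\ge3/2$ for some point $y_k$ in a fixed small compact neighborhood of $x$ in $M$.
  The varifold $D_1+D_2$ has density two at $x$ and at most one elsewhere.
  Hence $r_k\to0$ and $y_k\to x$.

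  Suppose that $r_k=0$ along a subsequence.
  Since $\Theta_k(y_k,0)$ is an integer, \eqref{Eq_Upper} shows that it equals two for $k\gg1$.
  Lemma~\ref{Lem_NoDrift} then applies to every sequence $s_k\to0$.
  Therefore, for some $\rho>0$ and all $k\gg1$, the part of $\Sigma_k$ in $B_\rho(y_k)\setminus\{y_k\}$ consists of two annular graphs.
  A punctured neighborhood of a point of the domain is connected, so the two annuli close up to two distinct discs.
  Allard's theorem, applied to each disc separately, gives (1).

  Suppose instead that $r_k>0$, and let $S$ be a blow-up with centers $y_k$ at scales $r_k$.
  By the choice of $r_k$, the density of $S$ is at most $3/2$ everywhere.
  By Lemma~\ref{Lem_Gap}, all of its tangent cones are planes of multiplicity one.
  Hence $S$ is smooth and embedded, and the convergence is smooth.
  The density ratio of $S$ in the unit ball is at least $3/2$.
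  By Lemma~\ref{Lem_Gap} and \eqref{Eq_Upper}, its density at infinity is two.

  Consequently $\Theta_k(y_k,R_kr_k)\to2$ if $R_k\to\infty$ sufficiently slowly.
  Lemma~\ref{Lem_NoDrift} now shows that $(\Sigma_k-y_k)/s_k\to K$ whenever $s_k\to0$ and $s_k/r_k\to\infty$.
  This implies the statement about annular graphs, and also that $K$ is the tangent cone of $S$ at infinity.

  If $S$ were disconnected, then each component would have density one at infinity and would be a plane.
  These planes would be parallel to $P_1$ and $P_2$ and would therefore intersect.
  This is impossible because $S$ is embedded.
  Thus $S$ is a neck.
\end{proof}

In case (2), $\Sigma_k\cap B_\rho(y_k)$ is diffeomorphic to $S$.
This proves Theorem~\ref{Thm_Limits}.
\qed

\section{The obstruction to the existence of a neck}

\subsection{A finite-dimensional model}
\label{Sec_Model}

Let $X$ be a closed, connected surface, not necessarily orientable, with a metric $g$ and two marked points $p_1,p_2$.
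Fix conformal coordinates centered at these points.
Denote by $Q$ the space of symmetric tensors which are locally real parts of holomorphic quadratic differentials with at most simple poles at $p_1$ and $p_2$.
This is the cotangent space to the Teichm\"uller space of $(X,p_1,p_2)$.

Choose a space $V$ of smooth, trace-free, symmetric tensors which are supported away from $p_1$ and $p_2$ and whose $L^2$ pairing with $Q$ is perfect.
For $\tau$ in a small ball $B\subset V$, set $g_\tau:=g+\tau$.
The conformal classes $[g_\tau]$ fill out a neighborhood of $[g]$ in the moduli space of twice marked surfaces.
After shrinking $B$, the pairing remains perfect for every $g_\tau$.
We call such a family a \textbf{slice}.

For $\tau\in B$ and $a=(a_1,a_2)\in\C^4\times\C^4$ there is a $g_\tau$--harmonic map $f_{\tau,a}\colon X\setminus\{p_1,p_2\}\to\R^4$ with an expansion \eqref{Eq_Expansion}.
It is unique up to a constant.
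To construct it, cut off the singular terms and invert the Laplacian; the error has integral zero because the singular terms have no flux.
The Laplacian of $g_\tau$ is analytic in $\tau$.
Hence the coefficients $m_i=m_i(\tau,a)$ are real analytic.
Set
\[
  E(\tau,a):=\re(a_1\cdot m_1+a_2\cdot m_2).
\]
For $f=f_{\tau,a}$, denote by $T:=\rd f\cdot\rd f-\frac12|\rd f|^2g_\tau$ the trace-free part of the induced metric.

\begin{prop}
  \label{Prop_Variation}
  The derivative of $E$ is
  \begin{equation}
    \label{Eq_dE}
    \rd E(\dot\tau,\dot a)
    =2\re(\dot a_1\cdot m_1+\dot a_2\cdot m_2)+\frac1{8\pi}\int_X\langle T,\dot\tau\rangle\,\vol_{g_\tau}.
  \end{equation}
  The map $f_{\tau,a}$ is weakly conformal if and only if $a_i\cdot a_i=a_i\cdot m_i=0$ for $i=1,2$ and $\partial_\tau E=0$.
\end{prop}

\begin{proof}
  Let $f=f_{\tau,a}$ and $\tilde f=f_{\tilde\tau,\tilde a}$.
  On a small circle around $p_i$, with $r=|z|$,
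  \[
    \oint(f\cdot\partial_r\tilde f-\tilde f\cdot\partial_rf)
    =8\pi\re(a_i\cdot\tilde m_i-\tilde a_i\cdot m_i).
  \]
  The two metrics agree near $p_1$ and $p_2$.
  Green's formula therefore gives
  \[
    \int_X\Big(\langle\rd f,\rd\tilde f\rangle_{g_\tau}\vol_{g_\tau}-\langle\rd f,\rd\tilde f\rangle_{g_{\tilde\tau}}\vol_{g_{\tilde\tau}}\Big)
    =8\pi\sum_i\re(a_i\cdot\tilde m_i-\tilde a_i\cdot m_i).
  \]
  Differentiating at $(\tilde\tau,\tilde a)=(\tau,a)$ yields
  \[
    \int_X\langle T,\dot\tau\rangle\,\vol_{g_\tau}=8\pi\sum_i\re(a_i\cdot\dot m_i-\dot a_i\cdot m_i),
  \]
  and \eqref{Eq_dE} follows.

  Up to a constant factor, $T$ is the real part of the holomorphic quadratic differential $(\partial_zf\cdot\partial_zf)\,\rd z^2$.
  Near $p_i$,
  \[
    \partial_zf\cdot\partial_zf=\frac{a_i\cdot a_i}{z^4}-\frac{2a_i\cdot m_i}{z^2}+O(|z|^{-1}).
  \]
  Thus the conditions at $p_1$ and $p_2$ say that $T$ has at most simple poles.
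  Given this, $T$ vanishes if and only if it is orthogonal to $V$, that is, if and only if $\partial_\tau E=0$.
\end{proof}

Formula \eqref{Eq_dE} is of the same kind as the one behind the Lagrangian immersions of moduli spaces of minimal surfaces found by P\'erez and Ros \cite{PR}.
It constrains the planes only if the coefficients $m_i$ have a component normal to the ends.
The next result shows that they do.

\subsection{The leading order term}

\begin{prop}
  \label{Prop_LeadingTerm}
  Let $f\colon X\setminus\{p_1,p_2\}\to\R^4$ be a neck, as in Proposition~\ref{Prop_Ends}.
  If $m_1\in\C a_1$, then $X$ is a sphere and $\alpha=\beta$.
\end{prop}

\begin{proof}
  Since $P_1$ and $P_2$ are transverse, $a_1,\bar a_1,a_2,\bar a_2$ is a basis of $\C^4$.
  Let $\ell\colon\C^4\to\C$ be the complex linear map which takes the value $1$ on $a_1$ and vanishes on the other three vectors.
  The function $u:=\ell\circ f$ is harmonic and extends smoothly over $p_2$.
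  Near $p_1$,
  \[
    u=\frac1z+\mathrm{const}+\ell(m_1)z+b\bar z+O(|z|^2)
    \quad\text{with}\quad b:=\ell(\bar m_1).
  \]

  Denote by $X_r$ the complement in $X$ of the disc $|z|<r$ around $p_1$.
  By Green's formula,
  \[
    \frac12\int_{X_r}|\rd u|^2
    =-\frac12\int_0^{2\pi}\re(\bar u\,r\partial_ru)\,\rd\theta
    =\frac{\pi}{r^2}+O(r^2).
  \]
  For small $r$, $u$ maps $\partial X_r$ diffeomorphically onto a Jordan curve.
  In terms of the Fourier coefficients $u_n$ of $u|_{\partial X_r}$, the enclosed area is $\pi\big|\sum_n n|u_n|^2\big|$.
  Since $u_{-1}=r^{-1}+br$, this equals
  \[
    \frac{\pi}{r^2}+2\pi\re b+O(r^2).
  \]
  The degree modulo two of $u|_{X_r}$ is one at every enclosed point, so every such point lies in the image.
  Hence $\int_{X_r}|\Jac u|$ is at least the enclosed area.
  Letting $r\to0$ gives
  \begin{equation}
    \label{Eq_AreaTheorem}
    \int_{X\setminus\{p_1\}}\Big(\frac12|\rd u|^2-|\Jac u|\Big)\le-2\pi\re b.
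  \end{equation}
  The integrand is non-negative and vanishes exactly where $u$ is weakly conformal.

  Suppose that $m_1\in\C a_1$.
  Then $b=0$, and so $u$ is weakly conformal.
  On the orientation double cover of $X$, the meromorphic $1$--forms $\partial u$ and $\partial\bar u$ therefore have product zero.
  The first has a pole at one preimage of $p_1$, and the second has a pole at the other.
  Hence the cover is disconnected; that is, $X$ is orientable.
  With the orientation defined by $z$, the function $u$ is meromorphic with a single simple pole.
  Thus $X$ is a sphere.

  Choose a global coordinate with $p_1=0$ and $p_2=\infty$.
  Then $f=2\re(a_1/z+a_2z)+\mathrm{const}$, and conformality says that $a_1\cdot a_2=0$.
  The span of $a_1$ and $a_2$ is then totally isotropic.
  It defines an orthogonal complex structure for which $P_1$ and $P_2$ are complex lines, and so $\alpha=\beta$.
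\end{proof}

\begin{remark}
  If $X$ is oriented, then $\zeta:=\partial\bar u$ is a holomorphic differential on $X$ with $\zeta(p_1)=\bar b\,\rd z$.
  The above computation with the signed Jacobian gives $\int_X|\partial_{\bar z}u|^2=-\pi\re b$.
  In fact, $\zeta$ is a multiple of the Bergman kernel of $X$ at $p_1$; see \cite{SS}.
  Thus $b\neq0$ expresses that the canonical system of $X$ has no base point at $p_1$.
  This is the property of ghost components used in \cite{DW}.
\end{remark}

\subsection{Proof of Theorem~\ref{Thm_Necks}}

Denote by $\cA$ the manifold of pairs $(a_1,a_2)$ of non-zero vectors with $a_i\cdot a_i=0$ which determine transverse planes.
Given a slice, denote by $\Pi\colon B\times\cA\to\cP$ the map which assigns these planes to $(\tau,a)$.
It is a submersion, and the kernel of $\rd\Pi$ consists of the $(\dot\tau,\dot a)$ with $\dot a_i\in\C a_i$.
By Proposition~\ref{Prop_Ends}, up to translation the necks are exactly the weakly conformal maps $f_{\tau,a}$ with $a\in\cA$, as the slice varies.

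\setcounter{step}{0}
\begin{step}
  \label{Step_Null}
  \emph{The set $\cW$ has measure zero.}
\end{step}

The pairs with $\alpha=\beta$ form a null set, and countably many slices cover all the moduli spaces.
Fix a slice, regard $E$ as a function on $B\times\cA$, and consider the smooth hypersurface
\[
  Y:=\{E=0,\ \rd E\neq0\}\subset B\times\cA.
\]
Let $f_{\tau,a}$ be a neck with $\alpha\neq\beta$.
By Proposition~\ref{Prop_Variation}, $E(\tau,a)=0$, and at this point
\[
  \rd E(\dot\tau,\dot a)=2\re(\dot a_1\cdot m_1+\dot a_2\cdot m_2).
\]
The tangent space of $\cA$ is given by $\dot a_i\cdot a_i=0$.
By Proposition~\ref{Prop_LeadingTerm}, $m_1\notin\C a_1$.
Hence $\rd E\neq0$, and $(\tau,a)\in Y$.

On the other hand, $a_i\cdot m_i=0$, so $\rd E$ vanishes on the kernel of $\rd\Pi$.
It is therefore the pullback of a non-zero covector on $\cP$, and this covector annihilates $\rd\Pi(T_{(\tau,a)}Y)$.
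Thus $(\tau,a)$ is a critical point of $\Pi|_Y$.
By Sard's theorem, the critical values form a null set.

\begin{step}
  \label{Step_Compact}
  \emph{Let $S_k$ be necks whose pairs of planes converge to $(P_1,P_2)\in\cP$.
  There is a neck $S$ for $(P_1,P_2)$ such that, along a subsequence, $S_k$ is diffeomorphic to $S$ and the marked conformal structure of $S_k$ converges to that of $S$.}
\end{step}

By Proposition~\ref{Prop_Ends}, we may shrink $S_k$ so much that outside $B_{1/k}(0)$ it consists of two graphs of slope at most $1/k$ over its planes, and $S_k\to P_1+P_2$ as varifolds.
This is Situation~\ref{Sit} with $M=\R^4$.
Since $S_k$ is connected, case (2) of Proposition~\ref{Prop_Alternative} holds; let $S$ be the resulting neck.

Let $\varepsilon>0$, and rescale $S_k$ as in that proposition.
There is an $R$ such that, for $k\gg1$, both $S$ and $S_k$ consist outside $B_R(0)$ of two graphs of slope at most $\varepsilon$ over $P_1$ and $P_2$.
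Identify these graphs by projecting to $P_1$ and $P_2$.
By the smooth convergence on compact sets, this identification extends to a diffeomorphism $S\to S_k$ whose dilatation is $1+O(\varepsilon)$.
Since $\varepsilon$ is arbitrary, the conformal structures converge in the Teichm\"uller metric.

\begin{step}
  \emph{Conclusion of the proof.}
\end{step}

By Step~\ref{Step_Compact}, $\cW$ is closed.
For $\alpha_0>0$, the set $\cP_0:=\{\alpha\ge\alpha_0\}\subset\cP$ is compact.
Step~\ref{Step_Compact} therefore also shows that the necks over $\cP_0$ have finitely many topological types, which proves (3).
It shows, moreover, that their conformal structures lie in finitely many slices, with $\tau$ in a relatively compact ball $B'\subset B$ in each.

For each of these slices, consider the tuples $(\tau,a,P_1,P_2)$ such that $\tau\in B'$, $a\in\cA$, $|a|=1$, $a_i\in P_i\otimes\C$, $(P_1,P_2)\in\cP_0$, and $f_{\tau,a}$ is weakly conformal.
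By Proposition~\ref{Prop_Variation}, they form a relatively compact semianalytic set.
The set $\cW\cap\cP_0$ is the union of the projections of these sets, and so it is subanalytic.
Consequently $W\cap\{\alpha\ge\alpha_0\}$ is a compact subanalytic subset of the plane.
By Step~\ref{Step_Null}, it has empty interior.
Such a set is a finite union of analytic arcs and points \cite{BM}.
This proves (1).

Finally, let $(P_1,P_2)\notin\cW$.
A minimal surface with tangent cone $P_1+P_2$ at infinity is then disconnected.
Each of its components has density at least one at infinity, and these densities add up to two.
By monotonicity, there are two components and both are planes.
This proves (2).
\qed

\section{Generic metrics}

\subsection{Double points are not exceptional}

A closed immersed minimal surface is \textbf{non-degenerate} if it has no non-zero normal Jacobi field.
White \cite{W91,W17} proved that for a residual set of smooth metrics every closed immersed minimal surface is non-degenerate.

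\begin{prop}
  \label{Prop_GenericAngles}
  For a residual set of smooth metrics on $M$, the following holds.
  If $\Sigma$ is a non-degenerate, closed, immersed minimal surface whose only self-intersections are transverse double points, then none of its double points is exceptional.
\end{prop}

\begin{proof}
  Consider a pair $(g,\Sigma)$ with $\Sigma$ as in the statement.
  By the implicit function theorem, there are an open neighborhood $U$ of $g$ and a continuous family $(\Sigma_h)_{h\in U}$ of such surfaces which contains every pair close to $(g,\Sigma)$ in the $C^\infty$ topology.
  The space of pairs is second countable, so countably many of these families cover it.
  Since $\cW$ is closed, the set of $h\in U$ for which $\Sigma_h$ has an exceptional double point is closed in $U$.
  It remains to show that this set has empty interior.

  Let $x$ be a double point of $\Sigma_h$ with tangent planes $(P_1,P_2)$.
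  Let $D$ be a small disc around $x$ in the first sheet.
  For every plane $P$ close to $P_1$ there is an $h$--minimal disc $D_P$ through $x$ which is tangent to $P$, and $D_P\to D$ smoothly as $P\to P_1$.
  Indeed, solve the Dirichlet problem over $D$ with affine boundary values.
  If $D$ is small, then the map from these boundary values to the $1$--jet at the center is a local diffeomorphism.

  The set $\cW$ is closed, null, and invariant under $\mathrm{O}(4)$.
  Hence $P$ can be chosen arbitrarily close to $P_1$ with $(P,P_2)\notin\cW$.
  Interpolate between $D_P$ and $D$ over an annulus in $D$ which surrounds $x$.
  The resulting surface has small mean curvature $H$, supported in this annulus, which is disjoint from all other parts of the surface.

  Choose a small function $\varphi$, supported near the annulus, which vanishes on the surface and has normal gradient $H/2$ along it.
  The surface is then minimal for $h':=e^{2\varphi}h$, and so it equals $\Sigma_{h'}$.
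  The metric at $x$ has not changed.
  Carrying this out at all double points gives metrics $h'$ arbitrarily close to $h$ for which no double point of $\Sigma_{h'}$ is exceptional.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Generic}}

Choose a metric which satisfies the conclusions of White's theorem and of Proposition~\ref{Prop_GenericAngles}.
By monotonicity, $\Sigma_k$ converges to $\Sigma$ in the Hausdorff distance.
Away from the double points, the convergence is smooth by Allard's theorem.
At the double points, case (2) of Theorem~\ref{Thm_Limits} cannot occur for any subsequence.
Hence, for $k\gg1$, $\Sigma_k$ is the graph of a normal section of $\Sigma$, and these sections tend to zero smoothly.
Since $\Sigma$ is non-degenerate, they vanish for $k\gg1$.
\qed

\appendix

\section{An exceptional arc}
\label{Sec_Example}

This appendix serves only to show that $W$ contains an arc off the diagonal.
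The example is a rational null curve with four simple poles, of the kind introduced by Bryant \cite{Bry}, and we claim no novelty for it.

Let $\beta\in(0,\pi/2]$ and set
\[
  c:=\cos\beta,\qquad k:=c+\sqrt{c^2+3},\qquad l:=c-\sqrt{c^2+3},\qquad q(z):=z^4-2cz^2+1.
\]
Define a harmonic map $(u,v)$ from the Riemann sphere, minus the zeros of $q$, to $\C^2$ by
\[
  u:=-\frac{z^3}{q}+\frac{\bar z}{\bar q},
  \qquad
  v:=\frac{1-lz^2}{2q}-\frac{1-k\bar z^2}{2\bar q}.
\]
Since $k+l=2c$ and $kl=-3$,
\begin{align*}
  q^2\,\partial_zu&=z^2(z^2+k)(z^2+l), &
  q^2\,\partial_z\bar u&=(kz^2+1)(lz^2+1),\\
  q^2\,\partial_zv&=z(z^2+k)(lz^2+1), &
  q^2\,\partial_z\bar v&=-z(z^2+l)(kz^2+1).
\end{align*}
Hence $\partial_zu\,\partial_z\bar u+\partial_zv\,\partial_z\bar v=0$; that is, the map is weakly conformal.
It is invariant under $z\mapsto-1/\bar z$.
It therefore descends to a real projective plane with two punctures, represented by $z=e^{\pm i\beta/2}$.

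The leading terms at these poles show that the ends have multiplicity one and are asymptotic to the planes spanned by
\[
  \big(ie^{\pm i\beta/2},\,0\big)
  \quad\text{and}\quad
  \big(0,\,\sqrt{c^2+3}\mp i\sin\beta\big).
\]
The second vector has length two.
The principal angles are therefore $\beta$ and $\alpha=2\arcsin(\frac12\sin\beta)$, and $0<\alpha<\beta$.

\end{document}
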